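\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Cover Time of Hypoelliptic Diffusions]{On the Cover Time of Hypoelliptic Diffusions on Sub-Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long a hypoelliptic diffusion on a compact sub-Riemannian manifold takes to pass within distance $\epsilon$ of every point. In dimension at least three, for every equiregular structure and for singular structures with a nondegenerate singular set, we find the leading term and prove that the fluctuations are Gumbel. The constant is governed by the least capacity of a unit ball in the nilpotent approximations. On nilmanifolds of step two we compute the centering completely. Its first term carries the Hausdorff dimension and its second term the topological dimension.
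\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected smooth manifold without boundary, of dimension $n\geq3$, and let $\mu$ be a probability measure on $M$ with smooth positive density. Let $X_1,\dots,X_k$ be smooth vector fields whose iterated brackets span every tangent space. We write $d$ for their Carnot--Carath\'eodory distance, $B(x,r)$ for its closed balls, and $V(x,r):=\mu(B(x,r))$. Let $(\xi_t,\PP_y)$ be the diffusion generated by the sub-Laplacian $L:=-\sum_iX_i^*X_i$, the adjoints being taken in $L^2(\mu)$. The arrival time at a closed set $A$ and the \emph{$\ep$-cover time} are
$$\tau_A:=\inf\{t\geq0:\xi_t\in A\},\qquad T_\ep:=\sup_{x\in M}\tau_{B(x,\ep)}.$$
The cover time problem asks for the size and the fluctuations of $T_\ep$ as $\ep\to0$. It measures the duration of an exhaustive random search by a particle which can move only in the directions $X_i$.

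For Brownian motion the problem has a long history. Matthews \cite{matthews} treated spheres. The leading term was found on surfaces by Dembo, Peres, Rosen and Zeitouni \cite{dprz}. On Riemannian manifolds of dimension $n\geq3$ it was found by Dembo, Peres and Rosen \cite{dpr}, and it is a multiple of $\ep^{2-n}\log(1/\ep)$ which depends only on $n$ and the volume. Finer results on the flat torus are in \cite{gdh}. The Poisson clumping heuristic of Aldous \cite{aldous} predicts Gumbel fluctuations. These were established by Janson \cite{janson} for coverings by independent small sets, by Belius \cite{belius} for random walk on the discrete torus, and in \cite{bht} for a large class of vertex-transitive graphs.

Much less is known when $L$ is not elliptic. The closest work is that of Chaleyat-Maurel and Le Gall \cite{cml}, who studied the Green's function, capacities of small sets and the Wiener sausage for a class of hypoelliptic diffusions in three dimensions. We know of no result which gives even the leading term of $T_\ep$. There are three obstacles. The singularity of the Green's function is not explicit. Small balls are not smooth and their shape changes from point to point. Finally, the exponent of $V(x,r)$ can jump on a set of measure zero.

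To state our results, let $n_i(x)$ be the dimension of the span at $x$ of the brackets of length at most $i$, with $n_0=0$, and put
$$Q(x):=\sum_{i\geq0}\big(n-n_i(x)\big),\qquad Q:=\max_{x\in M}Q(x),\qquad Z:=\{x\in M:Q(x)=Q\}.$$
The set $Z$ is closed, and the structure is called \emph{equiregular} when $Z=M$. We say that $Z$ is \emph{nondegenerate of dimension $D>0$} if
\begin{itemize}
\item[(Z1)] there is $c>0$ with $V(x,r)\geq c\,r^{Q-1}d(x,Z)$ for all $x\in M$ and $r\leq1$;
\item[(Z2)] every non-empty relatively open subset of $Z$ has box dimension $D$ for $d$, that is, its largest $\ep$-separated subset has $\ep^{-D+o(1)}$ points.
\end{itemize}
Every equiregular structure satisfies these conditions with $D=Q$.

The nilpotent approximation at $x$ (see Section \ref{coordinates}) consists of vector fields $\hat X_i$ on $\R^n$ and a multiple $\hat\mu$ of Lebesgue measure. We denote its distance by $\hat d$ and its closed balls by $\hat B_x(v,r)$. For compact sets in $M$ and in $\R^n$ respectively, define
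\begin{align*}
\cp(A)&:=\inf\Big\{\int_M\Big(\sum_i|X_i\phi|^2+\phi^2\Big)d\mu:\ \phi\in C^\infty(M),\ \phi\geq1\text{ near }A\Big\},\\
\Cp_x(A)&:=\inf\Big\{\int_{\R^n}\sum_i|\hat X_i\phi|^2d\hat\mu:\ \phi\in C_c^\infty(\R^n),\ \phi\geq1\text{ near }A\Big\}.
\end{align*}
Our analytic input is the following description of small targets.

\begin{prop}\label{prop capacity}
i) As $\ep\to0$ and $d(x,y)/\ep\to\infty$ we have $\cp(B(x,\ep))\,\EE_y\tau_{B(x,\ep)}\to1$, uniformly in $x$ and $y$. For fixed $x\neq y$,
$$\lim_{\ep\to0}\ep^{Q(x)-2}\,\EE_y\tau_{B(x,\ep)}=\frac1{\Cp_x(\hat B_x(0,1))}.$$
ii) Suppose that $Z$ is nondegenerate of dimension $D$, and put $c_\ep:=\inf_x\cp(B(x,\ep))$. Then
\begin{equation}\label{kappa}
\lim_{\ep\to0}\ep^{2-Q}c_\ep=\kappa:=\min_{z\in Z,\ v\in\R^n}\Cp_z(\hat B_z(v,1))>0.
\end{equation}
For each $\eta>0$ and all small $\ep$ there are at least $\ep^{-D+\eta}$ points $x$, more than $2\ep$ apart, with $\cp(B(x,\ep))\leq(1+\eta)c_\ep$.\\
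iii) Under the same hypothesis, for each $\eta>0$ there is $\eta'>0$ such that, for all small $\ep$,
$$\cp\big(B(x,\ep)\cup B(x',\ep)\big)\geq(1+\eta')c_\ep\qquad\text{whenever }d(x,x')\geq\eta\ep.$$
\end{prop}

We begin with nilmanifolds, where the answer is most explicit. Let $\G$ be a Carnot group of step two and $M=\Gamma\backslash\G$ its quotient by a lattice. Let $X_1,\dots,X_k$ be a left invariant basis of the first layer and $\mu$ the normalized Haar measure. Then $Q=2n-k$, and $\kappa$ is the capacity of the unit ball of $\G$.

\begin{Th}\label{theorem nil}
Let $M$ be a nilmanifold of step two. There is a constant $\mathcal H\in(0,\infty)$, given by \eqref{def H}, such that for all $y\in M$ and $s\in\R$,
$$\lim_{\ep\to0}\PP_y\Big(\kappa\,\ep^{Q-2}T_\ep\leq Q\log\frac1\ep+n\log\log\frac1\ep+\log(\mathcal HQ^n)+s\Big)=e^{-e^{-s}}.$$
\end{Th}

On a three dimensional Heisenberg manifold the centering thus begins with $4\log(1/\ep)+3\log\log(1/\ep)$. The coefficients differ because the last uncovered regions are much flatter than balls.

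All points of a nilmanifold are equally hard to reach. In general the hardest points decide the cover time, even when they form a set of measure zero.

\begin{Th}\label{theorem general}
Suppose that $Z$ is nondegenerate of dimension $D$, and let $\kappa$ be given by \eqref{kappa}.\\
i) For every $y\in M$, in $\PP_y$-probability,
$$\lim_{\ep\to0}\frac{T_\ep}{\ep^{2-Q}\log(1/\ep)}=\frac D\kappa.$$
ii) There are numbers $t_\ep$ such that for all $y\in M$ and $s\in\R$,
$$\lim_{\ep\to0}\PP_y\big(\kappa\,\ep^{Q-2}(T_\ep-t_\ep)\leq s\big)=e^{-e^{-s}}.$$
In particular both statements hold, with $D=Q$, for every equiregular structure.
\end{Th}

Consider for example the Martinet structure $X_1=\partial_1$, $X_2=\partial_2+\cos x_1\,\partial_3$ on $(\R/2\pi\mathbb Z)^3$. By \eqref{nsw} below, $V(x,r)\asymp r^4(|\sin x_1|+r)$, so $Z=\{\sin x_1=0\}$ is nondegenerate with $Q=5$ and $D=4$. A typical ball is reached in a time of order $\ep^{-2}$, but $T_\ep\sim4\kappa^{-1}\ep^{-3}\log(1/\ep)$.

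The fields may have varying rank and any step, and no assumption is made on abnormal geodesics. For Brownian motion on a Riemannian manifold, part i) reduces to the asymptotics of \cite{dpr}. We compute $t_\ep$ beyond its leading term only in the setting of Theorem \ref{theorem nil}, and we do not treat degenerate singular sets.

The paper is organized as follows. Section 2 collects the facts we need about sub-Riemannian geometry and derives capacity estimates from the singularity of the Green's function. In Section 3 we rescale a small target to the nilpotent approximation and prove Proposition \ref{prop capacity}. In Section 4 we solve the covering problem for a Poisson cloud of paths. Section 5 compares this cloud with the diffusion and completes the proofs of the theorems. The appendix contains a distance estimate for groups of step two.

\section{Overview of Sub-Riemannian Potential Theory}

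\subsection{Basic Definitions}
The letters $c$ and $C$ denote positive constants independent of $\ep$ and of the points involved. By Nagel, Stein and Wainger \cite{nsw}, for bounded $r$,
\begin{equation}\label{nsw}
V(x,r)\asymp\sum_I|\lambda_I(x)|\,r^{|I|}.
\end{equation}
Here $I$ runs over the $n$-tuples of brackets of length at most the maximal step, $|I|\geq n$ is their total length, and $\lambda_I$ is their determinant. Hence $\mu$ is doubling, and for $r\leq R$ bounded,
\begin{equation}\label{volume}
V(x,R)\geq c\,(R/r)^nV(x,r),\qquad V(x,r)\geq cr^Q,\qquad V(z,r)\leq Cr^Q\quad(z\in Z).
\end{equation}
The heat kernel satisfies
\begin{equation}\label{heat}
\frac{c\,e^{-Cd(x,y)^2/t}}{V(x,\sqrt t)}\leq p_t(x,y)\leq\frac{Ce^{-cd(x,y)^2/t}}{V(x,\sqrt t)}\quad(t\leq1),\qquad|p_t-1|\leq Ce^{-ct}\quad(t\geq1),
\end{equation}
and non-negative $L$-harmonic functions satisfy the scale invariant Harnack inequality; see \cite{jsc,saloff}. We will use two standard consequences for the exit time $\mathsf e_R$ from a small ball $B(x,R)$:
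\begin{equation}\label{exit}
\PP_x(\mathsf e_R\leq t)\leq Ce^{-cR^2/t},\qquad\sup_y\EE_y\mathsf e_R\leq CR^2.
\end{equation}

Put $\E(\phi):=\sum_i\|X_i\phi\|_2^2$ and $\E_\beta(\phi):=\E(\phi)+\beta\|\phi\|_2^2$ for $0<\beta\leq1$. Let $\cp_\beta$ be the capacity of $\E_\beta$, so that $\cp_\beta\leq\cp_1=\cp$, and let $G_\beta:=\int_0^\infty e^{-\beta t}p_t\,dt$ be the Green's function. We recall from \cite{fot} that capacities may be computed over finite energy functions which are at least $1$ quasi-everywhere on $A$. The minimizer is
$$e_A^\beta(y):=\EE_ye^{-\beta\tau_A}=\int G_\beta(y,w)\,d\nu_A^\beta(w),$$
where the second equality holds quasi-everywhere and at all points outside $A$. The equilibrium measure $\nu_A^\beta$ is carried by $A$, has mass $\cp_\beta(A)$, and satisfies $\E_\beta(e_A^\beta,\phi)=\int\phi\,d\nu_A^\beta$. Taking $\phi=1$ gives
\begin{equation}\label{mass}
\cp_\beta(A)=\beta\int e_A^\beta\,d\mu.
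\end{equation}
We omit the index $\beta$ when $\beta=1$.

\subsection{Coordinate Calculations}\label{coordinates}
Fix $z\in M$. Choose brackets $Y_1,\dots,Y_n$, of lengths $w_1,\dots,w_n$, which form a basis at $z$ and have $\sum_l w_l=Q(z)$. For $z'$ near $z$ put
$$\Psi_{z',\ep}(v):=\exp\Big(\sum_l\ep^{w_l}v_lY_l\Big)(z').$$
If $Q(z')=Q(z)$, the frame is also adapted at $z'$, so these are rescaled privileged coordinates at $z'$. The theorem on nilpotent approximation then takes the following form.

\begin{lemma}\label{nilpotent}
Let $z_j\to z$ with $Q(z_j)=Q(z)$, let $\ep_j\to0$, and write $\Psi_j:=\Psi_{z_j,\ep_j}$. Then
$$\ep_j\Psi_j^*X_i\to\hat X_i,\qquad\ep_j^{-Q(z)}\Psi_j^*\mu\to\hat\mu,\qquad\ep_j^{-1}d(\Psi_jv,\Psi_jv')\to\hat d(v,v').$$
The first two limits hold in $C^\infty_{\rm loc}$ and the third locally uniformly. The limits do not depend on the sequences. The $\hat X_i$ are bracket generating and the closed balls of $\hat d$ are compact. For each $R$, the balls $B(z_j,R\ep_j)$ eventually lie in the image under $\Psi_j$ of a fixed compact set.
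\end{lemma}

For $z_j=z$ see \cite{bellaiche,jean}. The convergence of the fields and measures is Taylor's formula, which is uniform in the base point. That it implies convergence of the distances is proved in \cite{aln}.

The next lemma says that two different unit balls can be told apart from the outside. Let $O_v$ be the unbounded component of $\R^n\setminus\hat B_z(v,1)$.

\begin{lemma}\label{two balls}
If $v\neq v'$, then the interior of $\hat B_z(v',1)$ meets $O_v$, or the interior of $\hat B_z(v,1)$ meets $O_{v'}$.
\end{lemma}

\begin{proof}
Suppose not. A closed ball of a length space is the closure of its interior. So $O_v$ is disjoint from $\hat B_z(v',1)$ and is contained in $O_{v'}$. By symmetry $O_v=O_{v'}=:O$. Every point of $\partial O$ is at distance $1$ from both centers, and every path from a center to $O$ crosses $\partial O$. Therefore
$$\hat d(v,w)=1+\hat d(\partial O,w)=\hat d(v',w)\qquad\text{for }w\in O.$$
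By Agrachev's theorem (\cite{agrachev}, \cite[Chapter 11]{abb}), the function $\frac12\hat d(v,\cdot)^2$ is smooth on an open dense set, and there its differential is the final covector of a normal geodesic which leaves $v$ at time $0$ and arrives at time $1$. Take $w\in O$ in this set for both $v$ and $v'$. The two covectors agree. Running the Hamiltonian flow backwards gives $v=v'$, a contradiction.
\end{proof}

\subsection{Capacity Estimates}

\begin{lemma}\label{green}
Let $r\leq1$ and $B=B(x,r)$. Then $\cp(B)\asymp V(x,r)/r^2\leq Cr$. If $d(x,y)\geq2r$, then
\begin{equation}\label{decay}
e_B^\beta(y)\leq\cp(B)\sup_{w\in B}G_\beta(w,y)\leq C\Big(\frac r{d(x,y)}+\frac r\beta\Big).
\end{equation}
\end{lemma}

\begin{proof}
We integrate \eqref{heat} in time, using doubling for $t\leq d(w,y)^2$ and \eqref{volume} with $n\geq3$ for larger $t$. This gives
\begin{equation}\label{green bound}
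G_\beta(w,y)\leq\frac{C\,d(w,y)^2}{V(w,d(w,y))}+\frac C\beta.
\end{equation}
A Lipschitz cut-off shows that $\cp(B)\leq CV(x,r)/r^2$, which is at most $Cr$ by \eqref{volume}. Summing \eqref{green bound} over dyadic annuli gives $\int_BG_1(w,y)\,d\mu(y)\leq Cr^2$ for $w\in B$. Hence $V(x,r)=\int_Be_B\,d\mu\leq Cr^2\cp(B)$. Finally \eqref{decay} follows from \eqref{green bound}, doubling and \eqref{volume}.
\end{proof}

For $\beta=1$ the right side of \eqref{decay} is at most $Cr/d(x,y)$, since $M$ has finite diameter.

\begin{lemma}\label{killing}
For every $\theta>0$ there is $C_\theta$ such that $\|e_A^\beta\|_2^2\leq\big(\theta+C_\theta\beta^{-2}\cp(A)\big)\cp_\beta(A)$. In particular $\cp_\beta(A)/\cp(A)\to1$ as $\beta^{-2}\cp(A)\to0$.
\end{lemma}

\begin{proof}
By the spectral theorem,
$$\|\phi\|_2^2\leq\theta\E(\phi)+\langle e^{\theta L}\phi,\phi\rangle\leq\theta\E(\phi)+(\sup p_\theta)\|\phi\|_1^2.$$
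Apply this to $e_A^\beta$ and use \eqref{mass}. The last claim follows from $\cp(A)\leq\cp_\beta(A)+\|e_A^\beta\|_2^2$.
\end{proof}

\begin{lemma}\label{radius}
There is $a>0$ with the following property. Let $A$ be a finite union of balls of small radius $r$, and $A^+$ the union of the concentric balls of radius $(1+\sigma)r$, where $0<\sigma\leq1$. Then $\cp(A)\geq(1-C\sigma^a-Cr^2)\cp(A^+)$.
\end{lemma}

\begin{proof}
Let $B=B(x,r)$ be one of the balls and suppose that $0<d(w,B)\leq\rho\leq r$. Moving along a geodesic from $w$ to $x$ we find $w'$ with $d(w,w')\leq2\rho$ and $B(w',\rho)\subset B$. By \eqref{heat}, $\PP_w(\xi_{\rho^2}\in B)\geq2c_0$ for a constant $c_0>0$. By \eqref{exit} there is therefore a constant $K$ such that, with probability at least $c_0$, the diffusion from $w$ hits $B$ before $d(\xi_t,B)$ reaches $K\rho$.

Now start at $y\in B(x,(1+\sigma)r)$. We apply this estimate and the strong Markov property with $\rho=K^j\sigma r$, for all $j\geq0$ with $\rho\leq r$. With probability at least $1-C\sigma^a$ the diffusion hits $B$ before leaving $B(x,(K+1)r)$. By \eqref{exit}, $e_A\geq1-C\sigma^a-Cr^2$ on $A^+$. The lemma follows from $\cp(A)=\E_1(e_A,e_{A^+})=\int e_A\,d\nu_{A^+}$.
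\end{proof}

\section{Proof of Proposition \ref{prop capacity}}

We first show that capacities converge under rescaling.

\begin{lemma}\label{convergence}
In the setting of Lemma \ref{nilpotent}, let $v_j\to v$ and $x_j:=\Psi_j(v_j)$. Then
$$\ep_j^{2-Q(z)}\cp(B(x_j,\ep_j))\to\Cp_z(\hat B_z(v,1)).$$
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(\R^n)$ be at least $1$ near $\hat B_z(v,1)$. For large $j$ the function $\phi\circ\Psi_j^{-1}$ is at least $1$ near $B(x_j,\ep_j)$, and $\ep_j^{2-Q(z)}\E_1(\phi\circ\Psi_j^{-1})\to\sum_i\int|\hat X_i\phi|^2d\hat\mu$. This gives the upper bound.

For the lower bound fix small $\sigma,\theta>0$, and let $e_j$ be the equilibrium potential of $B_j^+:=B(x_j,(1+\sigma)\ep_j)$. Put $f_j:=(1-\theta)^{-1}(e_j-\theta)_+\circ\Psi_j$. These functions take values in $[0,1]$. For large $j$ they equal $1$ on a fixed neighbourhood of $\hat B_z(v,1)$, and by \eqref{decay} they are supported in a fixed compact set. Take a subsequence along which the lower limit below is attained and $f_j\to f$ weakly in $L^2$. Then $(\ep_j\Psi_j^*X_i)f_j\to\hat X_if$ as distributions, so
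$$\sum_i\int|\hat X_if|^2d\hat\mu\leq(1-\theta)^{-2}\liminf_j\ep_j^{2-Q(z)}\cp(B_j^+).$$
By Friedrichs' lemma the mollifications of $f$ converge to $f$ in energy. The left side is therefore at least $\Cp_z(\hat B_z(v,1))$. Now apply Lemma \ref{radius} and let $\sigma,\theta\to0$.
\end{proof}

\subsection*{Proof of part i)}
Write $A=B(x,\ep)$ and $W(y)=\EE_y\tau_A$. The function $W$ vanishes on $A$ and solves $\E(W,\phi)=\int\phi\,d\mu$ for all $\phi$ vanishing on $A$. Hence
$$\frac1{\int W\,d\mu}=\inf\Big\{\E(\phi):\ \phi=0\text{ on }A,\ \int\phi\,d\mu=1\Big\}.$$
By \eqref{mass} we may take $\phi=(1-e_A)/(1-\cp(A))$, so the infimum is at most $(1+o(1))\cp(A)$. Conversely, for any competitor $\phi$ the function $1-\phi$ has mean zero. The spectral gap gives
$$\cp(A)=\E_1(e_A,1-\phi)\leq\E(\phi)^{1/2}\big(\cp(A)^{1/2}+C\|e_A\|_2\big).$$
Since $\|e_A\|_2^2=o(\cp(A))$ by Lemma \ref{killing}, we obtain $\cp(A)\int W\,d\mu\to1$.

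For $t\geq1$ the Markov property gives
$$e^{tL}W(y)-\PP_y(\tau_A\leq t)\sup W\leq W(y)\leq t+e^{tL}W(y).$$
Here $e^{tL}W=(1+O(e^{-ct}))\int W\,d\mu$ by \eqref{heat}, and $\PP_y(\tau_A\leq t)\leq Ce^t\ep/d(x,y)$ by \eqref{decay}. Passing to the limit with $t$ fixed and then letting $t\to\infty$ proves the first claim. The second follows from Lemma \ref{convergence}; the limiting capacity is positive by Lemma \ref{green} and \eqref{nsw}.

\subsection*{Proof of part ii)}
By Lemma \ref{green}, \eqref{volume} and (Z1),
\begin{equation}\label{away}
c_\ep\asymp\ep^{Q-2},\qquad\cp(B(x,\ep))\geq c\,c_\ep\,d(x,Z)/\ep.
\end{equation}
Suppose that $\ep_j\to0$ and $\cp(B(x_j,\ep_j))\leq2c_{\ep_j}$. Then $d(x_j,z_j)\leq C\ep_j$ for some $z_j\in Z$. Along a subsequence, $z_j\to z\in Z$ and $x_j=\Psi_j(v_j)$ with $v_j\to v$. Applying Lemma \ref{convergence} to almost minimizing points, we see that every limit point of $\ep^{2-Q}c_\ep$ equals $\Cp_z(\hat B_z(v,1))$ for some $z\in Z$ and $v$. The same lemma shows that it is at most $\Cp_z(\hat B_z(v,1))$ for all $z\in Z$ and $v$. This proves \eqref{kappa}.

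Let $(z,v)$ attain the minimum. By Lemma \ref{convergence}, for all $z'$ in a neighbourhood of $z$ in $Z$ and all small $\ep$, the point $x=\Psi_{z',\ep}(v)$ has $\cp(B(x,\ep))\leq(1+\eta)c_\ep$. Moreover $d(x,z')\leq K\ep$ for a constant $K$. We let $z'$ run over a largest $(2K+3)\ep$-separated subset of this neighbourhood and use (Z2).

\subsection*{Proof of part iii)}
Suppose the claim fails. Then there are $\ep_j\to0$ and balls $A_j=B(x_j,\ep_j)$ and $A_j'=B(x_j',\ep_j)$ with $d(x_j,x_j')\geq\eta\ep_j$ and $\cp(A_j\cup A_j')/c_{\ep_j}\to1$. We will show that, along a subsequence and after possibly exchanging the balls,
\begin{equation}\label{exposed}
1-e_{A_j}\geq c\quad\text{on a ball of radius }c\ep_j\text{ contained in }A_j'.
\end{equation}
The function $e_{A_j\cup A_j'}-e_{A_j}$ is then at least $c$ on that ball. By Lemma \ref{green} and \eqref{volume},
$$\cp(A_j\cup A_j')-\cp(A_j)=\E_1\big(e_{A_j\cup A_j'}-e_{A_j}\big)\geq c\,\ep_j^{Q-2},$$
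which is a contradiction.

If $d(x_j,x_j')/\ep_j$ is unbounded, \eqref{exposed} follows from \eqref{decay}. Otherwise, as in part ii), we may assume that $x_j=\Psi_j(v_j)$ and $x_j'=\Psi_j(v_j')$, where $v_j\to v$ and $v_j'\to v'\neq v$. By Lemma \ref{two balls} we may also assume that some $w_0\in O_v$ is interior to $\hat B_z(v',1)$.

Choose $R_1$ so that $e_{A_j}\leq1/4$ outside $B(z_j,R_1\ep_j)$. Join $w_0$, by a path in $O_v$, to a point $w_1$ with $\hat d(0,w_1)>R_1+1$. Choose $R$ so that this path lies in $\hat B_z(0,R-1)$. Let $h_j(y)$ be the probability that the diffusion from $y$ leaves $B(z_j,R\ep_j)$ before hitting $A_j$. By \eqref{exit}, $h_j(\Psi_jw_1)\geq3/4-C\ep_j^2$. The image of the path is covered by a bounded number of balls of radius $c\ep_j$, on whose doubles $h_j$ is $L$-harmonic. The Harnack inequality gives $h_j\geq c$ on $B(\Psi_jw_0,c\ep_j)$. The strong Markov property gives $1-e_{A_j}\geq\frac34h_j$, and \eqref{exposed} follows. This completes the proof of Proposition \ref{prop capacity}.

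\section{Covering by a Poisson Cloud of Paths}

From now on $Z$ is nondegenerate of dimension $D$. Note that $D\leq Q$ by \eqref{volume}. Put
$$\ell:=\log(1/\ep),\qquad\alpha:=\ep^{1/4},\qquad q(A):=\cp_\alpha(A)/c_\ep.$$
Let $\Pi_u$ consist of a Poisson number, with mean $u\alpha/c_\ep$, of independent copies of the diffusion. Each copy starts from $\mu$ and runs for an independent exponential time of mean $1/\alpha$. We couple these clouds so that they increase with $u$ and have independent increments. By \eqref{mass},
\begin{equation}\label{void}
\PP(\Pi_u\text{ misses }A)=e^{-uq(A)}.
\end{equation}
This is a finite volume version of Sznitman's random interlacements \cite{sznitman}, which were applied to cover times in \cite{belius}.

Let $\V_u^\sigma$ be the set of $x$ such that $\Pi_u$ misses $B(x,(1-\sigma)\ep)$. The points of $\V_u:=\V_u^0$ are called \emph{vacant}. These sets are open, so a vacant point of a given set $F$ can be chosen measurably from a countable dense subset of $F$. We write $U_u(F)$ for the event $\V_u\cap F\neq\emptyset$. A level $u=u(\ep)$ is \emph{critical} if $u=(D+o(1))\ell$.

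\subsection{Structure of the Vacant Set}
By Lemmas \ref{green} and \ref{killing}, $q(A)=(1+o(1))\cp(A)/c_\ep$ uniformly over unions of two balls of radius $O(\ep)$. Lemma \ref{radius} therefore has the following consequence. For every $\theta>0$ there is $\sigma>0$ such that, for small $\ep$,
\begin{equation}\label{shrink}
q\Big(\bigcup_{i=1,2}B(x_i',(1-2\sigma)\ep)\Big)\geq(1-\theta)\,q\Big(\bigcup_{i=1,2}B(x_i,\ep)\Big)\qquad\text{if }d(x_i,x_i')\leq\sigma\ep.
\end{equation}
If $x_1,x_2\in\V_u^\sigma$, the cloud misses the set on the left. We take $x_1=x_2$ and sum \eqref{void} over a $\sigma\ep$-net. For every $\theta>0$ and small $\ep$ this yields
\begin{equation}\label{first moment}
\PP(U_u(F))\leq C_\theta\,p\,e^{-(1-\theta)u}\qquad\text{if $F$ is covered by $p$ balls of radius $\ep$}.
\end{equation}

By \eqref{away} we can fix $K$ so that $q(B(x,\ep))\geq4Q/D$ outside $Z_\ep:=\{x:d(x,Z)<K\ep\}$. The set $Z_\ep$ is covered by $\ep^{-D+o(1)}$ balls of radius $\ep$. Also $\cp(B(x,3\ep))\leq Cc_\ep$ for $x\in Z_\ep$.

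Given $\eta\in(0,1)$ and $\sigma>0$, call $x\in\V_u^\sigma$ \emph{bad} if $q(B(x,\ep))>1+\eta$, or if there is $x'\in\V_u^\sigma$ with $\eta\ep\leq d(x,x')\leq\ep\ell^5$. All points of $\V_u^\sigma\setminus Z_\ep$ are bad.

\begin{lemma}\label{bad}
For every $\eta\in(0,1)$ there are $\sigma,c>0$ such that, at any critical level and for small $\ep$, the bad points are covered by $J$ balls of radius $\ep$, where $\EE J\leq\ep^c$.
\end{lemma}

\begin{proof}
Let $\eta'\leq\eta$ be as in Proposition \ref{prop capacity} iii). Choose $\theta<1/4$ with $(1-\theta)(1+\eta')>1$. Take $\sigma$ from \eqref{shrink}, and fix a maximal $\sigma\ep$-separated set in $M$. We count the points and pairs of this net which witness a bad point.

A bad point outside $Z_\ep$ gives a net point whose ball of radius $(1-2\sigma)\ep$ is missed and has $q\geq3Q/D$. The net has $O(\ep^{-Q})$ points, so the expected number of such witnesses is at most $\ep^{2Q-o(1)}$.

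A bad point in $Z_\ep$ gives a net point near $Z_\ep$, or such a point together with a second net point within distance $2\ep\ell^5$. The corresponding ball or union of two balls is missed and has $q\geq(1-\theta)(1+\eta')-o(1)$. By doubling there are at most $\ep^{-D-o(1)}$ candidates. The expected number of such witnesses is at most $\ep^{D((1-\theta)(1+\eta')-1)-o(1)}$.
\end{proof}

\begin{lemma}\label{decoupling}
Let $u$ be critical. Uniformly over sets $F,F'\subset Z_\ep$ of diameter at most $4\ep\ell$ with $d(F,F')\geq\ep\ell^4$,
$$\PP\big(U_u(F)\cap U_u(F')\big)\leq(1+o(1))\,\PP(U_u(F))\,\PP(U_u(F')).$$
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be balls of radius $5\ep\ell$ centered in $F$ and $F'$. Split $\Pi_u$ into three independent clouds: $\Pi^1$ contains the paths which miss $A'$, $\Pi^2$ those which hit $A'$ but not $A$, and $\Pi^3$ those which hit both. Let $U^1$ be the event that $F$ has a vacant point for $\Pi^1$, and $U^2$ the event that $F'$ has one for $\Pi^2$. The left side is at most $\PP(U^1)\PP(U^2)$.

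Let $x\in F$ and $B=B(x,\ep)$. By the strong Markov property, the mean number of paths which hit both $B$ and $A'$ is at most
$$\frac u{c_\ep}\Big(\cp_\alpha(B)\sup_Be_{A'}^\alpha+\cp_\alpha(A')\sup_{A'}e_B^\alpha\Big)\leq\frac{2u}{c_\ep}\cp(B)\cp(A')\sup_{A'\times B}G_\alpha.$$
By \eqref{decay} this is at most $C\ell(\ell^{-3}+\ep^{3/4}\ell)=o(1)$. On $U^1$ choose $x\in F$ vacant for $\Pi^1$. The cloud $\Pi^2$ always misses $B$, and $\Pi^3$ misses it with probability $1-o(1)$. Thus $\PP(U_u(F))\geq(1-o(1))\PP(U^1)$. In the same way $\PP(U_u(F'))\geq(1-o(1))\PP(U^2)$.
\end{proof}

\subsection{The Gumbel Law}\label{gumbel}
Fix a maximal $\ep$-separated set $\N\subset M$. For $z\in\N$ let $I_z(u)$ be the indicator of $U_u(B(z,\ep)\cap Z_\ep)$, and put $\Lambda^*(u):=\sum_z\EE I_z(u)$. This function is continuous and non-increasing. By Proposition \ref{prop capacity} ii) and \eqref{first moment}, for every $\theta>0$ and small $\ep$,
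\begin{equation}\label{rough}
\ep^{-D+\theta}e^{-(1+\theta)u}\leq\Lambda^*(u)\leq\ep^{-D-\theta}e^{-(1-\theta)u}\qquad(u\geq0).
\end{equation}
So there is a level $u_0$ with $\Lambda^*(u_0)=\ell^{1/2}$, and $u_0$ is critical.

We now cut $M$ into cells whose boundaries rarely meet the vacant set, using a random radius as in \cite{ckr}. Let $y_1,y_2,\dots$ be a maximal $\ep\ell$-separated set. For $\rho\in[\ep\ell,2\ep\ell]$ put
$$S:=\bigcup_i\{x:|d(x,y_i)-\rho|\leq\ep\},\qquad F_i:=\big(Z_\ep\cap B(y_i,\rho)\big)\setminus\Big(S\cup\bigcup_{j<i}B(y_j,\rho)\Big).$$
The cells $F_i$ cover $Z_\ep\setminus S$ and have diameter at most $4\ep\ell$. Points of different cells are more than $2\ep$ apart. If $\rho$ is uniformly distributed, doubling shows that a given ball of radius $\ep$ meets $S$ with probability at most $C/\ell$. We may therefore fix $\rho$ so that
\begin{equation}\label{layer}
\sum_{z\in\N:\,B(z,\ep)\cap S\neq\emptyset}\EE I_z(u)\leq C\ell^{-1/2}\qquad\text{for all }u\geq u_0.
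\end{equation}
Put $\Lambda(u):=\sum_i\PP(U_u(F_i))$. This function is also continuous and non-increasing, and $\Lambda\leq\Lambda^*$.

\begin{lemma}\label{shift}
There is a critical level $m=m_\ep$ with $\Lambda(m)=1$ and $m-u_0\to\infty$. For every $s\in\R$ we have $\Lambda(m+s)\to e^{-s}$.
\end{lemma}

\begin{proof}
If a vacant point $x\in F_i$ is not bad, then all vacant points of $F_i$ lie within $\eta\ep$ of $x$. They account for a bounded number of the indicators $I_z$. Lemma \ref{bad} and \eqref{layer} thus give $\Lambda^*(u_0)\leq C\Lambda(u_0)+o(1)$, so $\Lambda(u_0)\to\infty$. Hence there is $m>u_0$ with $\Lambda(m)=1$. It is critical by \eqref{rough}.

Let $u$ be critical and let $s\geq0$ be fixed. Condition on $\Pi_u$, and suppose that $F_i$ contains a vacant point $x$ which is not bad. Then $U_{u+s}(F_i)$ occurs if the new paths miss $B(x,\ep)$. It can occur only if they miss $B(x,(1-\eta)\ep)$. By \eqref{void} and Lemma \ref{radius}, its conditional probability lies between $e^{-s(1+\eta)}$ and $e^{-s(1-C\eta^a-o(1))}$. At most $J$ cells contain a bad point. Since $\eta$ is arbitrary,
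$$\Lambda(u+s)=(e^{-s}+o(1))\Lambda(u)+o(1).$$
The choice $u=u_0$ shows that $m-u_0\to\infty$. The choices $u=m$ and $u=m-s$ give the last claim.
\end{proof}

\begin{prop}\label{cloud gumbel}
For every $s\in\R$ we have $\PP(\V_{m+s}=\emptyset)\to e^{-e^{-s}}$.
\end{prop}

\begin{proof}
Let $\chi_i$ be the indicator of $U_{m+s}(F_i)$. By Lemma \ref{bad} and \eqref{layer},
$$\PP(\V_{m+s}=\emptyset)=\EE\prod_i(1-\chi_i)+o(1).$$
The $\chi_i$ are decreasing functions of the cloud. So are $\max_{i<j}\chi_i$ and $\sum_{i<j}\chi_i-\max_{i<j}\chi_i$. By the Harris--FKG inequality for Poisson processes \cite{lp}, decreasing functions have non-negative covariance. Therefore
$$0\leq\Cov\big(\max_{i<j}\chi_i,\chi_j\big)\leq\sum_{i<j}\Cov(\chi_i,\chi_j).$$
Induction on the number of cells gives the following form of Newman's inequality \cite{newman}:
$$0\leq\EE\prod_i(1-\chi_i)-\prod_i(1-\EE\chi_i)\leq\sum_{i<j}\Cov(\chi_i,\chi_j).$$
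By Lemma \ref{decoupling}, the pairs with $d(F_i,F_j)\geq\ep\ell^4$ contribute $o(1)\Lambda(m+s)^2=o(1)$. For any other pair, $\chi_i\chi_j=1$ forces $F_i$ to contain a bad point. A cell has at most $\ell^C$ such neighbours, so these pairs contribute at most $\ell^C\EE J=o(1)$. Finally $\max_i\EE\chi_i\to0$ by \eqref{first moment}, and $\sum_i\EE\chi_i\to e^{-s}$ by Lemma \ref{shift}.
\end{proof}

\subsection{Explicit Formulas on Nilmanifolds of Step Two}
Let $M=\Gamma\backslash\G$ be as in Theorem \ref{theorem nil}, so that $Z=M$ and $D=Q$. We identify $\G$ with $\R^n$ by exponential coordinates. We write $\|\cdot\|$ for a Euclidean norm in which the layers are orthogonal and the $X_i$ are orthonormal, and we put $|g|:=\hat d(0,g)$. Let $\delta_t$ be the Carnot dilations and $\vol$ the Haar measure which lifts $\mu$. The expression $v/u$ always means Euclidean scaling. The capacity $\Cp$ of $\G$ is left invariant and satisfies $\Cp(\delta_tA)=t^{Q-2}\Cp(A)$.

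For a non-empty closed set $E\subset\G$ let $f_E:=\hat d(\cdot,E)$. Lemma \ref{step two} in the appendix gives
\begin{equation}\label{lipschitz}
f_E(gh)\leq\|h\|+\big(f_E(g)^2+C\|h\|\big)^{1/2}.
\end{equation}
Thus $f_E$ is locally Lipschitz outside $E$ for the Euclidean norm. Moreover $\max(f_E,1/2)$ is Lipschitz on bounded sets, uniformly in $E$.

\begin{lemma}\label{nil capacity}
Uniformly over $x\in M$, compact $A\subset\hat B(0,4)$ and $\beta\in\{\alpha,1\}$,
$$\ep^{2-Q}\cp_\beta(x\,\delta_\ep A)=\Cp(A)+O(\ep^{1/Q}).$$
Moreover $\varphi(g):=\Cp\big(\hat B(0,1)\cup\hat B(g,1)\big)-\kappa\geq c\min(\|g\|,1)$.
\end{lemma}

\begin{proof}
Put $\theta=\ep^{1/Q}$. The fundamental solution on $\G$ is homogeneous of degree $2-Q$ \cite{folland}. So the equilibrium potential $\hat e$ of $A$ in $\G$ is at most $\theta$ outside $\hat B(0,C/\theta)$. By \eqref{decay}, the potential $e^\beta$ of $x\delta_\ep A$ is at most $\theta$ outside $B(x,C\ep/\theta)$. For small $\ep$ the map $g\mapsto x\delta_\ep g$ identifies these two balls and multiplies energies by $\ep^{Q-2}$. Hence each of the functions $(\hat e-\theta)_+/(1-\theta)$ and $(e^\beta-\theta)_+/(1-\theta)$ is a competitor for the other problem. The $L^2$ term costs at most $C(\ep/\theta)^Q=C\ep^{Q-1}$. This proves the first claim.

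Together with Proposition \ref{prop capacity} iii), it gives $\varphi(g)\geq c$ for $\|g\|\geq1$. Strong subadditivity of capacity gives
$$\Cp(A_1\cup A_3)+\Cp(A_2)\leq\Cp(A_1\cup A_2)+\Cp(A_2\cup A_3).$$
For the unit balls around $0$, $g$ and $gh$ this says $\varphi(gh)\leq\varphi(g)+\varphi(h)$. In exponential coordinates $g^p=pg$. With $p=\lceil1/\|g\|\rceil$ we get $p\,\varphi(g)\geq\varphi(pg)\geq c$.
\end{proof}

The next lemma is a first variation formula for capacity which requires no smoothness of the ball.

\begin{lemma}\label{variation}
There is a bounded random vector $\omega\in\R^n$ such that, for any finitely many $v_j\in\R^n$ and $s_j\in\R$,
$$\lim_{u\to\infty}u\Big[\kappa^{-1}\Cp\Big(\bigcup_j\hat B\big(v_j/u,\,1+s_j/u\big)\Big)-1\Big]=(Q-2)\,\EE\max_j(s_j-\omega\cdot v_j).$$
\end{lemma}

\begin{proof}
The set function $\Cp$ is finite and continuous from above on compact sets. By Lemma \ref{nil capacity} and \eqref{mass} it is a limit of multiples of hitting probabilities, so it is completely alternating. By Choquet's theorem \cite{matheron} there is a unique measure $\nu$ on the non-empty closed subsets of $\G$ with
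$$\nu\{E:E\cap A\neq\emptyset\}=\Cp(A)/\kappa\qquad\text{for all compact }A.$$
It is $\sigma$-finite. By uniqueness it is left invariant and homogeneous of degree $Q-2$ under dilations. In particular $\nu\{f_E(0)\leq t\}=t^{Q-2}$. Write $E=\delta_tE'$ with $f_{E'}(0)=1$. Homogeneity gives
$$d\nu=(Q-2)\,t^{Q-3}dt\,d\pi(E')$$
for a probability measure $\pi$.

By \eqref{lipschitz} and Rademacher's theorem, $f_E$ is differentiable almost everywhere outside $E$. Fubini's theorem and left invariance show that $f_E$ is differentiable at $0$ for $\nu$-almost every $E$. Dilations are linear, so the same holds for $\pi$-almost every $E'$. We let $\omega:=\nabla f_{E'}(0)$ under $\pi$. It is bounded by \eqref{lipschitz}.

The set $E=\delta_tE'$ meets the union of balls exactly when $f_E(v_j/u)\leq1+s_j/u$ for some $j$. By \eqref{lipschitz} this holds if $t\leq1-C/u$ and fails if $t\geq1+C/u$. For $t=1+s/u$ with $s$ bounded,
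$$f_E(v_j/u)=t\,f_{E'}\big(\delta_{1/t}v_j/u\big)=1+(s+\omega\cdot v_j)/u+o(1/u).$$
The lemma follows by dominated convergence.
\end{proof}

Let $\sigma_1<\sigma_2<\cdots$ be a Poisson process of rate $Q-2$ on $(0,\infty)$, and let $\omega_1,\omega_2,\dots$ be independent copies of $\omega$, independent of this process. Define
\begin{equation}\label{def H}
\Phi(v):=\min_i(\sigma_i+\omega_i\cdot v),\qquad\mathcal H:=e^{Q-2}\,\EE\,\frac{\one\{\sup\Phi>1\}}{\vol\{\Phi>0\}}.
\end{equation}
The set $\{\Phi>0\}$ is an intersection of Poisson half-spaces. Such cells also describe the last holes in the Euclidean coverings of \cite{janson,aldous}.

\begin{prop}\label{centering}
We have $0<\mathcal H<\infty$ and $m_\ep=Q\ell+n\log\ell+\log(\mathcal HQ^n)+o(1)$.
\end{prop}

\begin{proof}
Put $u=m_\ep$ and $W:=\V_u^{1/u}\supset\V_u$. We count the holes by integrating the reciprocal of their volume:
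$$Y:=\int_W\frac{\one\{\V_u\cap B(x,\ep/2)\neq\emptyset\}}{\mu(W\cap B(x,\ep))}\,d\mu(x).$$
Let $\varrho(x)$ be the larger of $1/2$ and $\ep^{-1}$ times the distance from $x$ to the cloud. For $|v/u|\leq1$ put
$$\Phi_x(v):=u\big(\varrho(x\,\delta_\ep(v/u))-1\big)+1.$$
In the variable $v$, the set $W$ is $\{\Phi_x>0\}$, the set $\V_u$ is $\{\Phi_x>1\}$, and $\mu$ becomes $\ep^Qu^{-n}\vol$. By \eqref{lipschitz} the functions $\Phi_x$ are uniformly Lipschitz. Hence a point with $\Phi_x>1$ and $|v/u|\leq1/2$ is the center of a Euclidean ball of fixed radius on which $\Phi_x>0$. In particular the integrand of $Y$ is at most $C\ep^{-Q}u^n$.

We first claim that $\EE Y=\Lambda(u)+o(1)$. Apply Lemma \ref{bad} with $\eta=1/4$, and note that $W\subset\V_u^\sigma$ for small $\ep$. Call $W\cap B(x,\ep/4)$ a \emph{hole} if $x\in W$ and this set has no bad point. A hole has diameter at most $\ep/4$, and no other point of $W$ lies within $\ep\ell^5$ of any of its points. It contributes $1$ to $Y$ if it meets $\V_u$, and $0$ otherwise. Unless it meets $\V_u\cap S$, it contributes the same amount to the number of cells $F_i$ which meet $\V_u$. The rest of $W$ is covered by $J$ balls of radius $2\ep$, and contributes at most $Cu^nJ$ to either quantity. The claim follows from Lemma \ref{bad} and \eqref{layer}.

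We now compute $\EE Y$. All limits below are uniform in $x$. By Lemma \ref{nil capacity} we may replace $q(x\delta_\ep A)$ by $\Cp(A)/\kappa$ in \eqref{void}, at the cost of a factor $1+o(1)$. Thus
\begin{equation}\label{one point}
\PP(x\in W)=(1+o(1))\exp\big(-u(1-1/u)^{Q-2}\big)=(1+o(1))\,e^{Q-2}e^{-u}.
\end{equation}
Let $v_0=0$ and $s_0\geq0$, and take finitely many further $v_j$ and $s_j$. Lemma \ref{variation} gives
$$\PP\big(\Phi_x(v_j)>s_j\text{ for all }j\ \big|\ x\in W\big)\to\exp\Big(-(Q-2)\,\EE\max_j(s_j-\omega\cdot v_j)\Big).$$
The right side is the probability that $\Phi(v_j)>s_j$ for all $j$. By the Lipschitz bound, $\Phi_x$ conditioned on $x\in W$ converges in law to $\Phi$, locally uniformly.

The second part of Lemma \ref{nil capacity}, after a dilation by $1-1/u$, gives
$$\PP(\Phi_x(v)>0\mid x\in W)\leq Ce^{-c\|v\|}.$$
The same bound then holds for $\PP(\Phi(v)>0)$. So the conditional expected volume of $\{\Phi_x>0,\ \|v\|>R\}$ tends to zero as $R\to\infty$, uniformly in $\ep$. By the Lipschitz bound, so does the conditional probability that $\Phi_x(v)>1$ for some $v$ with $\|v\|>R$ and $|v/u|\leq1/2$. The corresponding statements hold for $\Phi$. It therefore suffices to pass to the limit in the bounded functional
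$$\frac{\one\{\max_{\|v\|\leq R}\Phi_x>1\}}{\vol\{\Phi_x>0,\ \|v\|\leq R+1\}}.$$
This functional is almost surely continuous at $\Phi$. Indeed, $\Phi$ is concave with $\Phi(0)>0$, so $\{\Phi=0\}$ is a null set. Also $\sigma_1$ is exponential and independent of $\Phi-\sigma_1$, so the maximum has no atom at $1$.

Combining this with \eqref{one point} we obtain
$$1+o(1)=\EE Y=(\mathcal H+o(1))\,\ep^{-Q}u^ne^{-u}.$$
Here $\mathcal H<\infty$ because the functional is bounded. We have $\mathcal H>0$ because $\vol\{\Phi>0\}<\infty$ almost surely and $\PP(\sigma_1>1)>0$. Taking logarithms and using $u\sim Q\ell$ finishes the proof.
\end{proof}

\section{Asymptotic Law of the Cover Time}

\subsection{From the Cloud to the Diffusion}
Fix $y\in M$ and $s\in\R$, and put $u=m_\ep+s$ and $b=\ell^2$. Let $N$ be Poisson with mean $u\alpha/c_\ep$, and let $\zeta_1,\zeta_2,\dots$ be exponential with mean $1/\alpha$. These variables are independent of each other and of $\xi$. Starting at time $0$, cut the path of $\xi$ alternately into \emph{gaps} of duration $b$ and \emph{blocks} of durations $\zeta_1,\zeta_2,\dots$. The $N$th block ends at time
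$$\Theta_s:=\sum_{j\leq N}(b+\zeta_j).$$
The variable $c_\ep\Theta_s$ has mean $u(1+\alpha b)=u+o(1)$. Its variance is at most $Cuc_\ep/\alpha$, which tends to zero because $c_\ep\leq C\ep$. Thus
\begin{equation}\label{clock}
c_\ep\Theta_s-m_\ep\to s\qquad\text{in probability}.
\end{equation}

\begin{lemma}\label{transfer}
We have $\PP_y(T_\ep\leq\Theta_s)=\PP(\V_u=\emptyset)+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{heat}, given the earlier blocks, the starting point of a block has a law within $Ce^{-cb}$ of $\mu$ in total variation. The law of the first $N$ blocks is therefore within $Ce^{-cb}\,\EE N=o(1)$ of the law of $\Pi_u$. We define $\V_u$ and $I_z=I_z(u)$ for the blocks as we did for the cloud. If $\V_u=\emptyset$ then $T_\ep\leq\Theta_s$. It remains to show that the gaps rarely complete a covering which the blocks leave incomplete.

Given the blocks, the gaps are bridges of duration $b$. The first half of a bridge from $w$ to $w'$ has density $p_{b/2}(\xi_{b/2},w')/p_b(w,w')\leq C$ with respect to $\PP_w$. By reversibility the second half obeys the same bound with respect to $\PP_{w'}$. So the bridge hits $B(z,2\ep)$ with probability at most $C(h_z(w)+h_z(w'))$, where $h_z(w):=\PP_w(\tau_{B(z,2\ep)}\leq b)$. Put
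$$\Xi:=\sum_{z\in\N}I_z\Big(h_z(y)+\sum_\gamma\big(h_z(\gamma^-)+h_z(\gamma^+)\big)\Big),$$
where $\gamma$ runs over the first $N$ blocks and $\gamma^\pm$ are its endpoints. If $I_z=1$ and no gap hits $B(z,2\ep)$, then $T_\ep>\Theta_s$. Hence
$$\PP_y(T_\ep\leq\Theta_s,\ \V_u\neq\emptyset)\leq\PP_y(\V_u\not\subset Z_\ep)+\EE_y\min(1,C\Xi).$$
The right side depends only on the blocks, so up to $o(1)$ we may estimate it for $\Pi_u$. The first term tends to zero by Lemma \ref{bad}. We show that $\EE\Xi\to0$.

We have $h_z\leq e\cdot e^{1/b}_{B(z,2\ep)}$. By \eqref{mass}, $\int h_z\,d\mu\leq Cbc_\ep$ whenever $B(z,\ep)$ meets $Z_\ep$. Both endpoints of a path of the cloud have law $\mu$, and adding a path can only decrease $I_z$. Mecke's formula \cite{lp} therefore bounds the mean of the terms involving $\gamma^\pm$ by
$$\Lambda^*(u)\cdot\frac{u\alpha}{c_\ep}\cdot Cbc_\ep\leq C\ell^{7/2}\ep^{1/4}.$$
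Here we used $\Lambda^*(u)\leq\Lambda^*(u_0)=\ell^{1/2}$.

For the terms $I_zh_z(y)$ there are two cases. If $d(z,y)\geq\ep\ell^3$, then $h_z(y)\leq C\ell^{-3}$ by \eqref{decay}, and these terms contribute at most $C\ell^{-5/2}$. There are at most $\ell^C$ other points $z$, and by \eqref{first moment} each has $\EE I_z\leq Ce^{-u/2}$. Thus $\EE\Xi\to0$.
\end{proof}

\subsection{Proof of Theorems \ref{theorem nil} and \ref{theorem general}}
By Lemma \ref{transfer} and Proposition \ref{cloud gumbel}, $\PP_y(T_\ep\leq\Theta_s)\to e^{-e^{-s}}$ for every $s$. If $s'<s<s''$, then \eqref{clock} gives
$$\PP_y(T_\ep\leq\Theta_{s'})-o(1)\leq\PP_y(c_\ep T_\ep\leq m_\ep+s)\leq\PP_y(T_\ep\leq\Theta_{s''})+o(1).$$
Letting $s',s''\to s$ we conclude that
\begin{equation}\label{final}
\PP_y(c_\ep T_\ep-m_\ep\leq s)\to e^{-e^{-s}}.
\end{equation}
We have $c_\ep\sim\kappa\ep^{Q-2}$ by \eqref{kappa}, and $m_\ep\sim D\log(1/\ep)$ by Lemma \ref{shift}. Both parts of Theorem \ref{theorem general} follow, with $t_\ep=m_\ep/c_\ep$.

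On a nilmanifold of step two, Lemma \ref{nil capacity} gives $c_\ep=\kappa\ep^{Q-2}(1+O(\ep^{1/Q}))$. Since $\ep^{1/Q}m_\ep\to0$, we may replace $c_\ep$ by $\kappa\ep^{Q-2}$ in \eqref{final}. Inserting the value of $m_\ep$ from Proposition \ref{centering} proves Theorem \ref{theorem nil}.

\section{Appendix -- A Distance Estimate in Step Two}

It is known that in step two the distance from a point is locally Lipschitz in charts away from that point; see \cite[Chapter 12]{abb}. We give a direct proof of the form used in \eqref{lipschitz}.

\begin{lemma}\label{step two}
In a Carnot group of step two, $|hw|\leq\|h\|+(|w|^2+C\|h\|)^{1/2}$ for all $h$ and $w$.
\end{lemma}

\begin{proof}
Write $h=h_1h_2$ with $h_1$ in the first layer and $h_2$ in the second. Then $|hw|\leq\|h\|+|h_2w|$. We can write $h_2=\sum_jb_j[X_{i_j},X_{l_j}]$, with a bounded number of terms, $b_j\geq0$ and $\sum_jb_j\leq C\|h\|$. A minimizing geodesic to $w$ is given by a path $x(t)=\sum_ix_i(t)X_i$ on $[0,1]$ with
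$$x(0)=0,\qquad w=x(1)+\frac12\int_0^1[x,\dot x]\,dt,\qquad\int_0^1\|\dot x\|^2dt=|w|^2.$$

Fix disjoint sets $P_j$, each consisting of $2k+2$ positive integers. Choose $f_j(t)=\sum_{p\in P_j}a_pe^{2\pi\mathrm ipt}$ which satisfies the $2k+1$ complex linear conditions
$$f_j(0)=0,\qquad\int_0^1f_j\dot x_i\,dt=\int_0^1\dot f_j\dot x_i\,dt=0\quad(1\leq i\leq k),$$
and scale it so that $\pi\sum_{p\in P_j}p|a_p|^2=b_j$. Put $y:=\sum_j(\operatorname{Re}f_j\,X_{i_j}+\operatorname{Im}f_j\,X_{l_j})$. Then $y(0)=y(1)=0$. Orthogonality of different frequencies gives
$$\frac12\int_0^1[y,\dot y]\,dt=h_2,\qquad\int_0^1\|\dot y\|^2dt\leq C\|h\|.$$
Integration by parts and the linear conditions give $\int[x,\dot y]\,dt=\int[y,\dot x]\,dt=0$ and $\int\dot x\cdot\dot y\,dt=0$. So the horizontal path determined by $x+y$ ends at $h_2w$ and has energy at most $|w|^2+C\|h\|$.
\end{proof}

\end{document}
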